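\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Upper bounds for Max-Cut in $K_6$-free graphs via self-dual subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Carlson, Kolla, Li, Mani, Sudakov and Trevisan conjectured that every $H$-free $d$-degenerate graph with $m$ edges has a cut of size $m/2+\Omega_H(m/\sqrt d)$. This is true for $H=K_3$. We show that it already fails for $H=K_6$, by constructing $K_6$-free $d$-regular graphs whose maximum cut is $m/2+O(m/d^{6/11})$. Among cliques, only $K_4$ and $K_5$ remain undecided. The same construction refutes a conjecture of Alon, Bollob\'as, Krivelevich and Sudakov for every $K_r$ with $r\ge 9$. For signed graphs we show that both conjectures fail for $K_5$.
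\end{abstract}

\section{Introduction}

Let $G$ be a graph with $n$ vertices and $m$ edges, and write $f(G)$ for the largest number of edges in a bipartite subgraph of $G$. A random partition shows that $f(G)\ge m/2$, and the difference $f(G)-m/2$ is called the \emph{surplus} of $G$. Edwards~\cite{Ed} proved that the surplus is always $\Omega(\sqrt m)$, which is attained by complete graphs. A long line of work, begun by Erd\H{o}s and Lov\'asz, asks how much more can be guaranteed when $G$ contains no copy of a fixed graph $H$. Since every graph is contained in a clique, the central case is $H=K_r$.

The case of triangles is well understood. Shearer~\cite{Sh} showed that a triangle-free graph with degrees $d_1,\dots,d_n$ has surplus $\Omega(\sum_i\sqrt{d_i})$. Alon~\cite{Al} showed that its surplus is $\Omega(m^{4/5})$ and that this is best possible. Two conjectures describe what was expected for other forbidden graphs. Recall that a graph is \emph{$d$-degenerate} if each of its subgraphs has a vertex of degree at most $d$.

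\begin{conjecture}[Carlson, Kolla, Li, Mani, Sudakov and Trevisan~\cite{CKLMST}]\label{conj:deg}
For every $H$ there is $c>0$ such that every $H$-free $d$-degenerate graph $G$ with $m$ edges has $f(G)\ge(\frac12+\frac{c}{\sqrt d})m$.
\end{conjecture}

\begin{conjecture}[Alon, Bollob\'as, Krivelevich and Sudakov~\cite{ABKS}]\label{conj:abks}
For every $H$ there are $c,\varepsilon>0$ such that every $H$-free graph $G$ with $m$ edges has $f(G)\ge\frac m2+cm^{3/4+\varepsilon}$.
\end{conjecture}

It is shown in~\cite{CKLMST} that the first conjecture implies the second. The first holds when $H$ is a cycle, $K_{2,s}$ or $K_{3,s}$, and when $H$ becomes a forest after one vertex is deleted~\cite{AKS,CKLMST}. For $K_r$-free graphs, \cite{CKLMST} obtained surplus $\Omega(m/d^{1-1/(2r-4)})$, and further bounds appear in~\cite{GJS,BJS}. Jin, Milojevi\'c, Tomon and Zhang~\cite{JMTZ} proved the bound $\Omega_r(m^{0.51})$, whose exponent does not depend on $r$. This exponent was raised to $0.55$ by Janzer, Tomon and Yip~\cite{JTY} and to $0.614-o(1)$ by Yip~\cite{Yip}. In the other direction, the natural examples are random graphs and pseudorandom graphs such as those of~\cite{BIP,HIV}. Their least eigenvalue has order $-\sqrt d$, in agreement with both conjectures.

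\paragraph{Counterexamples with a small forbidden clique.}
Our main result is that Conjecture~\ref{conj:deg} breaks down almost immediately after the triangle.

\begin{theorem}\label{thm:main}
For every $r\ge6$ there is a constant $C=C(r)$ such that, for infinitely many $d$, some $K_r$-free $d$-regular graph $G$ with $m$ edges satisfies
\[
f(G)\le\Bigl(\frac12+\frac{C}{d^{(2r-6)/(3r-7)}}\Bigr)m
\qquad\text{and}\qquad
f(G)\le\frac m2+Cm^{(5r-9)/(7r-15)} .
\]
In particular, there are $K_6$-free $d$-regular graphs with surplus $O(m/d^{6/11})$.
\end{theorem}

\noindent
A $d$-regular graph is $d$-degenerate, and $6/11>1/2$. The exponent in the second bound equals $3/4$ at $r=9$. This gives the following.

\begin{corollary}\label{cor:false}
Conjecture~\ref{conj:deg} is false for every $H$ containing $K_6$. Conjecture~\ref{conj:abks} is false for every $H$ containing $K_9$.
\end{corollary}

\paragraph{The approach.}
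In~\cite{CKLMST}, large cuts are obtained from explicit solutions of the Max-Cut semidefinite program (SDP). We use the dual program, and construct graphs whose adjacency matrix becomes positive semidefinite after adding a multiple of the identity that is much smaller than $\sqrt d$. We assign a \emph{slope} to pairs of points of a finite plane of characteristic two, and join two points when their slope lies in a self-dual subspace $K$. These graphs are closely related to the Cayley graphs on Galois rings studied by Chen, Ray-Chaudhuri and Xiang~\cite{CRX}. The underlying algebra is that of Kerdock codes~\cite{HKCSS}, which also give de Caen's graphs with small least eigenvalue~\cite{dC}.

The eigenvalue bound holds for every $K$, so we are free to choose $K$ at random. The main work is then to count cliques. We have to control the $\F_2$-linear relations among the $15$ slopes of six points, and the count that we need for $K_6$ is as small as if all these slopes were independent. We obtain it by differentiating the relations.

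\paragraph{Signed graphs.}
We are not able to decide Conjecture~\ref{conj:deg} for $K_4$ or $K_5$. We can, however, go one step further if edges carry signs. A signed graph has a symmetric adjacency matrix $A$ with entries in $\{0,\pm1\}$ and zero diagonal. We let $f(G)$ be the maximum, over $s\in\{\pm1\}^n$, of the number of edges $xy$ with $A_{xy}s_xs_y=-1$. When all signs are positive this is the usual Max-Cut. The SDP bound of~\cite[Theorem 1.1]{CKLMST} holds equally for signed graphs: one multiplies the $j$th coordinate of the $i$th vector by the sign of the edge $ij$. The next theorem shows that no argument which ignores signs in this way can prove either conjecture for $K_5$.

\begin{theorem}\label{thm:signed}
For every power of two $q$ there is a signed graph $G$ on $q^4$ vertices whose underlying graph is $K_5$-free and regular of degree $d=q^2(q-1)$, and for which $f(G)\le m/2+q^5/4$. Its surplus is therefore $O(m/d^{2/3})=O(m^{5/7})$.
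\end{theorem}

\section{Upper bounds for Max-Cut using SDP duality}\label{sec:construction}

We use the simplest dual solution of the Max-Cut SDP, which gives the following standard bound (see~\cite{MP,Al}).

\begin{lemma}\label{lem:dual}
Let $G$ be a graph or signed graph with adjacency matrix $A$. If $A+\lambda I$ is positive semidefinite, then $f(G)\le m/2+\lambda n/4$.
\end{lemma}
\begin{proof}
The cut given by $s\in\{\pm1\}^n$ has size $m/2-s^TAs/4$, and $s^TAs\ge-\lambda n$.
\end{proof}

Let $q=2^\ell$, let $F=\F_{q^2}$, and let $\Tr\colon F\to\F_2$ be the trace. The bilinear form $\Tr(ab)$ on $F$ is nondegenerate, and $\Tr(a^2)=\Tr(a)$. An $\F_2$-subspace $K\subset F$ is \emph{self-dual} if $K=K^\perp$ for this form; the subfield $\F_q$ is an example. A self-dual subspace has $q$ elements. It contains $1$, since $\Tr(k)=\Tr(k^2)=0$ for all $k\in K$.

For points $x=(u,c)$ and $x'=(u',c')$ of $F^2$ with $u\ne u'$, define the \emph{slope}
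\begin{equation}\label{eq:slope}
\sigma(x,x')=\frac{c+c'}{(u+u')^2}+\frac{u'}{u+u'} .
\end{equation}
Note that $\sigma(x',x)=\sigma(x,x')+1$. Given a self-dual $K$ and a set $U\subseteq F$, let $G(K,U)$ be the graph on $U\times F$ in which $x$ and $x'$ are adjacent when $u\ne u'$ and $\sigma(x,x')\in K$. This relation is symmetric because $1\in K$.

\begin{proposition}\label{prop:spectrum}
Let $K$ be self-dual and $|U|\ge2$. Then $G=G(K,U)$ is regular of degree $q(|U|-1)$, its least eigenvalue is at least $-q$, and
\[
f(G)\le\Bigl(\frac12+\frac1{2(|U|-1)}\Bigr)m .
\]
\end{proposition}
\begin{proof}
For $v\in U\setminus\{u\}$, the neighbors of $(u,c)$ with first coordinate $v$ are the $q$ points
\[
\bigl(v,\ c+k(u+v)^2+v(u+v)\bigr),\qquad k\in K.
\]
This gives the degree.

For $\xi\in F$, consider the functions of the form $(u,c)\mapsto\phi(u)(-1)^{\Tr(\xi c)}$. These spaces are mutually orthogonal, span all functions on $U\times F$, and are invariant under the adjacency matrix $A$. Put
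\[
W_\xi=\{w\in F:\xi w^2\in K\},
\]
which is an additive subgroup of $F$. Summing over $k$ and using $K^\perp=K$, we see that $A+qI$ acts on $\phi$ as $qN_\xi$, where
\[
N_\xi(u,v)=\begin{cases}(-1)^{\Tr(\xi v(u+v))}&\text{if }u+v\in W_\xi,\\ 0&\text{otherwise.}\end{cases}
\]
The formula is also correct for $u=v$, where it gives $1$.

The matrix $N_\xi$ is block diagonal, with one block for each coset of $W_\xi$ that meets $U$. For $w,w'\in W_\xi$ we have $\Tr(\xi ww')=\Tr(\xi w^2\cdot\xi w'^2)=0$. If $u,v\in a+W_\xi$, we apply this to $w=v+a$ and $w'=u+v$ and get
\[
N_\xi(u,v)=(-1)^{\Tr(\xi au)}(-1)^{\Tr(\xi av)} .
\]
Thus every block is positive semidefinite, and hence so is $A+qI$. The bound on $f(G)$ follows from Lemma~\ref{lem:dual} and $m=nq(|U|-1)/2$.
\end{proof}

The surplus in Proposition~\ref{prop:spectrum} is $o(m/\sqrt d)$ as soon as $|U|/q\to\infty$. So we want to choose $K$ and a set $U$ much larger than $q$ such that $G(K,U)$ has no $K_6$. The choice of $K$ matters: if $K=\F_q$, then $\F_q\times\{0\}$ is a clique in $G(K,F)$.

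\section{Counting cliques}\label{sec:count}

In this section and the next, implied constants depend only on the number of points under consideration, and never on $q$.

A \emph{$j$-configuration} is a tuple $X=(x_1,\dots,x_j)$ of points $x_i=(u_i,c_i)\in F^2$ with distinct first coordinates. Let $\Lambda(X)$ be the $\F_2$-span of $1$ and the slopes $\sigma(x_a,x_b)$. The \emph{rank} of $X$ is $\rho(X)=\dim\Lambda(X)-1$, and its \emph{weight} is $q^{-\rho(X)}$. We call $X$ \emph{free} if $\rho(X)=\binom j2$.

\begin{lemma}\label{lem:prob}
If $K$ is a uniformly random self-dual subspace, then a given $j$-configuration $X$ is a clique of $G(K,F)$ with probability $O(q^{-\rho(X)})$.
\end{lemma}
\begin{proof}
On the kernel $F_0$ of the trace, the form $\Tr(ab)$ is alternating with radical $\F_2$. Self-dual subspaces correspond to the maximal isotropic subspaces of the symplectic space $F_0/\F_2$, which has dimension $2(\ell-1)$. A symplectic space of dimension $2t$ over $\F_2$ has $\prod_{i=1}^t(2^i+1)$ maximal isotropic subspaces.

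Now $X$ is a clique exactly when $\Lambda(X)\subseteq K$. This is impossible unless $\Lambda(X)$ is isotropic. In that case, writing $\rho=\rho(X)$, its probability is
\[
\prod_{i=\ell-\rho}^{\ell-1}\frac1{2^i+1}\le2^{\rho(\rho+1)/2}q^{-\rho}.\qedhere
\]
\end{proof}

The goal of this section is the following estimate.

\begin{proposition}\label{prop:weight}
For every $r\ge6$, the total weight of all $r$-configurations is $O(q^9)$.
\end{proposition}

\noindent
For $r=6$ this has the same order as the contribution $q^{24}\cdot q^{-15}$ of the free configurations. We prove it by adding one point at a time. Given a $j$-configuration $X$ and a point $x=(u,c)$ with $u\notin\{u_1,\dots,u_j\}$, put
\[
h(x)=\rho(x_1,\dots,x_j,x)-\rho(X)\in\{0,1,\dots,j\}.
\]
We say that $x$ is \emph{dependent} on $X$ if $h(x)=0$.

\begin{lemma}\label{lem:extend}
Let $X$ be a $j$-configuration. Then $h(x)=j$ for all but $O(q^2)$ points $x$, and $h(x)\ge\min(j-1,3)$ for all but $O(1)$ points $x$.
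\end{lemma}
\begin{proof}
Call $I\subseteq[j]$ a \emph{relation} of $x$ if $\sum_{i\in I}\sigma(x,x_i)\in\Lambda(X)$. Under symmetric difference, the relations of $x$ form an $\F_2$-space of dimension $j-h(x)$. By \eqref{eq:slope},
\[
\sum_{i\in I}\sigma(x,x_i)=c\,p_I(u)^2+g_I(u),
\]
where
\[
p_I(u)=\sum_{i\in I}\frac1{u+u_i},\qquad
g_I(u)=\sum_{i\in I}\Bigl(\frac{c_i}{(u+u_i)^2}+\frac{u_i}{u+u_i}\Bigr).
\]
For nonempty $I$, the rational function $p_I$ has a pole. It is therefore nonzero, and it has fewer than $j$ zeros.

Fix a nonempty $I$ and $\lambda\in\Lambda(X)$; there are $O(1)$ choices. The equation $cp_I(u)^2+g_I(u)=\lambda$ determines $c$ from $u$ unless $p_I(u)=0$, so it has $O(q^2)$ solutions. This proves the first assertion.

Next fix distinct nonempty sets $I,J$ and $\lambda,\mu\in\Lambda(X)$. If $cp_I^2+g_I=\lambda$ and $cp_J^2+g_J=\mu$ at $x$, then $u$ is a zero of
\[
R=p_J^2(g_I+\lambda)+p_I^2(g_J+\mu).
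\]
In characteristic two, squares have derivative zero, and $g_I'=up_I^2+p_I$. Hence
\[
R'=p_J^2p_I+p_I^2p_J=p_I\,p_J\,p_{I\triangle J}\ne0 .
\]
So $R$ is a nonzero rational function of bounded degree, and there are $O(1)$ possible values of $u$. If $p_I(u)\ne0$, then $u$ determines $c$.

It follows that, apart from $O(1)$ points $x$, either $x$ has at most one nonempty relation, or every relation $I$ of $x$ satisfies $p_I(u)=0$. In the first case $h(x)\ge j-1$. In the second case $h(x)$ is at least the dimension of the $\F_2$-span of the $j$ distinct nonzero elements $1/(u+u_i)$. This dimension is at least $\lceil\log_2(j+1)\rceil\ge\min(j-1,3)$.
\end{proof}

Lemma~\ref{lem:extend} alone gives only $O(q^{10})$ in Proposition~\ref{prop:weight}, which just fails to contradict Conjecture~\ref{conj:deg} for $K_6$. The missing factor of $q$ comes from showing that dependent points are rare.

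\begin{lemma}\label{lem:dependent}
Let $j\in\{4,5\}$. The number of $j$-configurations that have a dependent point is $O(q^{4j-2})$.
\end{lemma}
\begin{proof}
If $x=(u,c)$ is dependent on $X$, then there are graphs $E_1,\dots,E_j$ on $[j]$ and $\varepsilon_1,\dots,\varepsilon_j\in\F_2$ such that
\begin{equation}\label{eq:system}
\sigma(x,x_i)=\lambda_i:=\varepsilon_i+\sum_{ab\in E_i,\ a<b}\sigma(x_a,x_b)\qquad(1\le i\le j).
\end{equation}
Fix one of the finitely many choices of these data. Regard the $u_i,c_i$ as indeterminates, and let $k=\F_2(u_1,c_1,\dots,u_j,c_j)$. We will show that \eqref{eq:system} has no solution over the algebraic closure of $k$ with $u\notin\{u_1,\dots,u_j\}$.

This suffices. Indeed, express the last condition by an equation $w\prod_i(u+u_i)=1$ in a new variable $w$, apply the Nullstellensatz, and clear denominators. We obtain a nonzero polynomial over $\F_2$, independent of $q$, which vanishes at every configuration for which \eqref{eq:system} is solvable. It has $O(|F|^{2j-1})=O(q^{4j-2})$ zeros in $F^{2j}$.

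So suppose that $(u,c)$ is such a solution. Put
\[
z_i=\frac1{u+u_i},\qquad L_{ia}=\sum_{b:\ ab\in E_i}\frac1{u_a+u_b}.
\]
The $z_i$ are distinct and nonzero, and $L_{ia}=0$ if and only if $E_i$ has no edge at $a$.

\medskip\noindent\emph{Step 1: differentiating the system.}
The $i$th equation reads $c+c_i=u_i(u+u_i)+\lambda_i(u+u_i)^2$. Adding the first two equations shows that $u$ is a root of a polynomial over $k$ of degree at most two, with linear coefficient $u_1+u_2\ne0$. Hence $u$ is separable over $k$ and $c\in k(u)$, so every derivation $D$ of $k$ extends to $k(u)$. For a point $x_a$ write $\theta_a=Dc_a+u_aDu_a$. Differentiating \eqref{eq:slope} gives
\begin{equation}\label{eq:derivative}
D\sigma(x_a,x_b)=\frac{\theta_a+\theta_b}{(u_a+u_b)^2}+\frac{Du_a+Du_b}{u_a+u_b},
\end{equation}
and the same formula holds with $x$ in place of $x_a$.

Fix $a\in[j]$ and apply two derivations to \eqref{eq:system}. For $D=\partial/\partial c_a$ we have $\theta_b=\mathbf 1_{b=a}$ and $Du_b=0$, so $D\lambda_i=L_{ia}^2$. For $D=\partial/\partial u_a+u_a\,\partial/\partial c_a$ we have $\theta_b=0$ and $Du_b=\mathbf 1_{b=a}$, so $D\lambda_i=L_{ia}$. By \eqref{eq:derivative}, there are $\alpha,\alpha',\beta,\beta'\in k(u)$, depending on $a$ but not on $i$, such that
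\[
L_{ia}^2=(\alpha+\mathbf 1_{i=a})z_i^2+\alpha'z_i,\qquad
L_{ia}=\beta'z_i^2+(\beta+\mathbf 1_{i=a})z_i .
\]
Comparing these, we find that the $j-1$ distinct elements $z_i$ with $i\ne a$ are roots of
\[
\beta'^2z^3+(\beta^2+\alpha)z+\alpha'.
\]
Call $a$ \emph{exceptional} if $\beta'\ne0$. In that case $j=4$ and $\sum_{i\ne a}z_i=0$. Since the $z_i$ are distinct, at most one index is exceptional. Every other index $a$ satisfies
\begin{equation}\label{eq:regular}
L_{ia}=\beta z_i\quad(i\ne a),\qquad L_{aa}=(\beta+1)z_a .
\end{equation}
Call a non-exceptional index \emph{active} if $\beta\ne0$, and \emph{passive} if $\beta=0$.

\medskip\noindent\emph{Step 2: no index is active.}
Suppose that $a$ is active. The elements $y_b=1/(u_a+u_b)$, $b\ne a$, are algebraically independent. By \eqref{eq:regular}, the $L_i:=L_{ia}$ with $i\ne a$ are distinct nonzero linear forms in the $y_b$ over $\F_2$. They satisfy $\beta/L_i=u+u_a+1/y_i$, and therefore
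\begin{equation}\label{eq:beta}
\beta=\frac{(y_i+y_s)L_iL_s}{y_iy_s(L_i+L_s)}\qquad\text{for distinct }i,s\ne a.
\end{equation}
For distinct $i,s,t\ne a$, equating two such expressions gives
\[
(y_i+y_s)\,y_t\,L_s\,(L_i+L_t)=(y_i+y_t)\,y_s\,L_t\,(L_i+L_s).
\]
By unique factorization,
\begin{equation}\label{eq:ufd}
\{L_s,\ L_i+L_t\}=\{y_s,\ y_i+y_t\}.
\end{equation}
If $L_s=y_s$ for all $s\ne a$, then $\beta=1$ and $u=u_a$, which is excluded. If $j=5$, applying \eqref{eq:ufd} with two different pairs $\{i,t\}$ forces $L_s=y_s$. Hence $j=4$.

Now \eqref{eq:ufd} says that each of $L_i+y_i$, $L_s+y_s$, $L_t+y_t$ is either $0$ or $y_i+y_s+y_t$, and that their sum is $0$. They are not all zero, so after renaming the indices,
\begin{equation}\label{eq:pattern}
L_i=y_i,\qquad L_s=y_i+y_t,\qquad L_t=y_i+y_s .
\end{equation}
From \eqref{eq:beta} and $u=u_i+\beta/L_i$ we get
\[
u=u_i+\frac{(u_i+u_s)(u_i+u_t)}{u_a+u_i}=\frac{u_i(u_a+u_s+u_t)+u_su_t}{u_a+u_i}.
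\]
This rational function determines $a$: its denominator determines the pair $\{a,i\}$, and its numerator is not symmetric in $u_a$ and $u_i$. So $a$ is the only active index.

On the other hand, \eqref{eq:pattern} shows that $at\in E_s$ and $as\in E_t$. Thus $L_{st}\ne0$ and $L_{ts}\ne0$, and by \eqref{eq:regular} neither $s$ nor $t$ is passive. They are then both exceptional, a contradiction.

\medskip\noindent\emph{Step 3: conclusion.}
All indices, with at most one exception, are now passive. Let $b$ be passive. For every other passive index $a$ we have $L_{ba}=0$, so $E_b$ has no edge at $a$. But $L_{bb}=z_b\ne0$, so $E_b$ has an edge at $b$. Therefore there is an exceptional index $e$, and $be$ is the only edge of $E_b$ at $b$. Then $1/(u+u_b)=L_{bb}=1/(u_b+u_e)$, so $u=u_e$. This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weight}]
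The free $j$-configurations have total weight at most $q^{4j-\binom j2}$. For $j=1,\dots,6$ these bounds are
\[
q^4,\quad q^7,\quad q^9,\quad q^{10},\quad q^{10},\quad q^9 .
\]
Let $N_j$ be the total weight of the $j$-configurations that are not free, so $N_1=0$.

Adding a point $x$ to a $j$-configuration $X$ multiplies the weight by $q^{-h(x)}$. The result is free exactly when $X$ is free and $h(x)=j$. The points with $h(x)=j$ contribute at most $q^{4-j}$ to $\sum_xq^{-h(x)}$. For the remaining points, Lemma~\ref{lem:extend} gives
\begin{equation}\label{eq:step}
\sum_{x:\ h(x)<j}q^{-h(x)}=
\begin{cases}
O(q^{3-j})&\text{if }j\le3,\\
O(1)&\text{if }j\ge4,\\
O(q^{-1})&\text{if }j\ge4\text{ and }X\text{ has no dependent point.}
\end{cases}
\end{equation}
For $j\le3$ it follows that
\[
N_{j+1}=O\bigl(q^{4-j}N_j+q^{3-j}q^{4j-\binom j2}\bigr).
\]
Hence $N_2=O(q^6)$, $N_3=O(q^8)$ and $N_4=O(q^9)$.

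Let $j\in\{4,5\}$. By Lemma~\ref{lem:dependent}, the free $j$-configurations with a dependent point have total weight $O(q^{4j-2-\binom j2})=O(q^8)$. By \eqref{eq:step},
\[
N_{j+1}=O\bigl(N_j+q^8+q^{10}\cdot q^{-1}\bigr).
\]
Hence $N_5$ and $N_6$ are $O(q^9)$, which proves the case $r=6$. Each further point multiplies the total weight by $O(1)$, again by \eqref{eq:step}.
\end{proof}

\section{Max-Cut in $K_r$-free graphs}\label{sec:kr}

We now choose $K$ and $U$. The cliques of $G(K,F)$ come in large families with the same first coordinates, and deleting one element of $U$ destroys a whole family.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $r\ge6$ and let $q$ be a large power of two. By Lemma~\ref{lem:prob} and Proposition~\ref{prop:weight}, there is a self-dual $K$ for which $G(K,F)$ has $O(q^9)$ copies of $K_r$. The vertices of a clique have distinct first coordinates. Call an $r$-subset of $F$ \emph{bad} if it is the set of first coordinates of some copy of $K_r$.

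For $\gamma\in F$ and $k\in K$, the map
\[
(u,c)\mapsto(u,\ c+\gamma+ku^2)
\]
adds $k$ to every slope, so it is an automorphism of $G(K,F)$. These $q^3$ maps preserve first coordinates, and they send a given copy of $K_r$ to $q^3$ different copies. Therefore there are at most $Bq^6$ bad sets, where $B$ depends only on $r$.

Choose $\eta>0$ with $B\eta^{r-1}\le1/2$ and $\eta\le1$. Select each element of $F$ independently with probability $p=\eta q^{-4/(r-1)}$, and delete one element from each bad set that was selected entirely. The expected number of remaining elements is at least
\[
pq^2-Bq^6p^r=pq^2(1-B\eta^{r-1})\ge pq^2/2 .
\]
Hence there is a set $U$ of size $\lfloor pq^2/2\rfloor=\Theta(q^{(2r-6)/(r-1)})$ that contains no bad set. The graph $G=G(K,U)$ is $K_r$-free. By Proposition~\ref{prop:spectrum} it is $d$-regular, with
\[
d=\Theta(q|U|)=\Theta\bigl(q^{(3r-7)/(r-1)}\bigr),\qquad
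m=\Theta(q^3|U|^2)=\Theta\bigl(q^{(7r-15)/(r-1)}\bigr),
\]
and its surplus is
\[
O(m/|U|)=O\bigl(q^{(5r-9)/(r-1)}\bigr).
\]
Since $|U|=\Theta(d^{(2r-6)/(3r-7)})$, both bounds follow.
\end{proof}

\section{Max-Cut in signed $K_5$-free graphs}\label{sec:signed}

The construction in this section is explicit. It uses quadratic forms in characteristic two, as in the codes of Delsarte and Goethals~\cite{DG}. The identity that excludes $K_5$ is an analogue over $\F_q$ of the parity argument in Mermin's pentagram~\cite{Me}.

\begin{proof}[Proof of Theorem~\ref{thm:signed}]
Let $\psi(t)=(-1)^{\Tr(t)}$, where $\Tr$ is now the trace from $\F_q$ to $\F_2$. For $x=(a,b)\in\F_q\times\F_q^3$, define a quadratic form on $\F_q^3$ and a real vector indexed by $\F_q^3$ by
\[
Q_x(w)=aw_2w_3+a^2w_1w_3+a^3w_1w_2+\sum_{k=1}^3b_kw_k^2,
\qquad v_x(w)=\frac{\psi(Q_x(w))}q .
\]
Then $\langle v_x,v_x\rangle=q$. Let $y=(a',b')\ne x$ and $Q=Q_x+Q_y$. If $a=a'$, then $\psi\circ Q$ is a nontrivial additive character, so $\langle v_x,v_y\rangle=0$. If $a\ne a'$, the polarization of $Q$ is a nonzero alternating form whose radical is spanned by
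\[
p=(a+a',\ a^2+a'^2,\ a^3+a'^3).
\]
Squaring the character sum gives
\[
\langle v_x,v_y\rangle^2=q^{-4}\cdot q^3\sum_{t\in\F_q}\psi\bigl(t^2Q(p)\bigr)=\mathbf 1_{Q(p)=0}.
\]
So the Gram matrix of the $v_x$ equals $A+qI$, where $A$ is the adjacency matrix of a signed graph $G$. Two vertices are adjacent exactly when $a\ne a'$ and $Q(p)=0$, that is,
\begin{equation}\label{eq:signed-edge}
(a+a')^3(a^3+a'^3)=\sum_{k=1}^3(b_k+b_k')(a^{2k}+a'^{2k}).
\end{equation}
Given $x$ and $a'\ne a$, there are $q^2$ solutions $b'$, so $G$ is regular of degree $q^2(q-1)$. Lemma~\ref{lem:dual} gives $f(G)\le m/2+q^5/4$.

Suppose that five vertices are pairwise adjacent. Their first coordinates $a_1,\dots,a_5$ are distinct. Put $\mu_i=\prod_{l\ne i}(a_i+a_l)^{-1}$. By Lagrange interpolation, $\sum_i\mu_ia_i^k=0$ for $0\le k\le3$. Thus the sums $S_k=\sum_i\mu_i^2a_i^k$ satisfy
\[
S_0=S_2=S_4=S_6=0 .
\]
Multiply equation \eqref{eq:signed-edge} for the pair $\{i,l\}$ by $\mu_i^2\mu_l^2$, and sum over all ten pairs. On the right, the $k$th $b$-coordinate of the $i$th vertex has coefficient $\mu_i^2(a_i^{2k}S_0+S_{2k})=0$. On the left,
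\[
(a+a')^3(a^3+a'^3)=(a^6+a^5a'+a^4a'^2)+(a'^6+a'^5a+a'^4a^2),
\]
so the sum equals
\[
\sum_{i\ne l}\mu_i^2\mu_l^2(a_i^6+a_i^5a_l+a_i^4a_l^2)=S_6S_0+S_5S_1+S_4S_2+S_3^2 .
\]
We conclude that $S_1S_5+S_2S_4+S_3^2=0$.

This expression is the Pfaffian of the alternating matrix $(S_{k+l})_{0\le k,l\le3}$. That matrix is the Gram matrix, for the standard bilinear form on $\F_q^5$, of the four vectors $(\mu_ia_i^k)_{i=1}^5$ with $0\le k\le3$. These vectors are linearly independent and orthogonal to the all-ones vector $\mathbf 1$, so they form a basis of $\mathbf 1^\perp$. Since $\mathbf 1\cdot\mathbf 1=5\ne0$ in $\F_q$, the form is nondegenerate on $\mathbf 1^\perp$. Hence the Pfaffian is nonzero, a contradiction.
\end{proof}

\begin{remark}
The proof gives $q^4$ nonzero vectors in $\mathbb R^{q^3}$ such that any five of them include an orthogonal pair. Superlinear families of this kind, with five replaced by a large constant, were found by Alon and Szegedy~\cite{AS}.
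\end{remark}

\section{Concluding Remarks}

We have shown that Conjecture~\ref{conj:deg} fails for $K_r$ whenever $r\ge6$. It holds for $K_3$, and the cases $K_4$ and $K_5$ remain open. Our argument does not reach them. Already for $K_5$, the bound on the total weight of configurations is $O(q^{10})$, and deletion then gives a set $U$ of size about $q^{3/4}$, while we need $|U|$ to exceed $q$. Theorem~\ref{thm:signed} shows that a proof of the conjecture for $K_5$ would have to use the positivity of the edges.

Conjecture~\ref{conj:abks} remains open for $K_r$ with $4\le r\le8$. The free $7$-configurations have total weight at most $q^7$. If the other $7$-configurations contribute no more than this, then the proof in Section~\ref{sec:kr} would give $K_7$-free graphs with surplus $O(m^{14/19})$, refuting the conjecture for $K_7$. We have not proved this. It would require an analogue of Lemma~\ref{lem:dependent} for configurations that already satisfy some relations.

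\end{document}
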